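# Handle decomposition of a $G$-manifold bounded by its orbit space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a Lie group $G$ act properly and isometrically on a Riemannian manifold $M$ with compact orbit space. Then $M$ is built from at most $C$ equivariant handles, where $C$ depends only on the dimension, a lower curvature bound and the diameter of $M/G$. No bound on the volume, on $\dim M$ or on $G$ is needed. For trivial $G$ this gives a Morse function with at most $C$ critical points, which strengthens Gromov's Betti number theorem.

## 1. Introduction

Let $G$ be a Lie group. A *Riemannian $G$-manifold* is a smooth manifold $M$ without boundary, with a smooth proper $G$-action and a complete invariant Riemannian metric. The orbit space $M/G$ is assumed connected and carries the distance between orbits. Curvature bounds on $M/G$ are meant in the sense of Alexandrov. If $M$ has sectional curvature $\ge\kappa$, then $M/G$ has curvature $\ge\kappa$ [B-G-P].

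A *$G$-handle* is a space $G\times_H(D(V)\times D(W))$, where $H$ is a compact subgroup and $D(V),D(W)$ are the unit discs of orthogonal representations of $H$. It is attached along $G\times_H(S(V)\times D(W))$. Let $\mu(M)$ be the least number of $G$-handles from which $M$ can be built. Equivalently, it is the least number of critical orbits of an invariant function whose critical orbits are all non-degenerate (see [Wa]). For trivial $G$ it is the *Morse number* of $M$.

Cell structures on $G$-manifolds are known to exist. Illman [I] and Matumoto-Shiota [Ma-S] obtained them from triangulations of the orbit space, and Murayama-Shiota [Mu-S] triangulated the map $M\to M/G$ itself. These results do not say how many cells are needed. Curvature and diameter cannot bound the number of simplexes, as the lens spaces $S^3/\mathbf Z_p$ show.

For trivial $G$, Gromov [G] bounded the sum of the Betti numbers by the dimension, a lower curvature bound and the diameter. Weiss [We] bounded the number of cells of a complex dominating $M$. Yamaguchi [Y] bounded certain hierarchical coverings by contractible balls, and Fujioka [F] the number of extremal subsets of an Alexandrov space. None of these results bounds the Morse number. To my knowledge such a bound was known only under further hypotheses. Examples are simple connectivity in dimension $\ge5$, where homology determines the Morse number ([S], [B]), and a lower volume bound, where finiteness theorems apply ([G-P-W], [K]). In this paper we remove these hypotheses and allow any group.

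**Theorem (Number of handles).** *For each integer $n\ge0$ and each $a\ge0$ there is a number $C(n,a)$ with the following property. Let $G$ be a Lie group and $M$ a Riemannian $G$-manifold. Assume that $M/G$ is compact, of dimension $\le n$, of diameter $\le D$ and of curvature $\ge\kappa$, where $\kappa D^2\ge-a$. Then $\mu(M)\le C(n,a)$.*

**Corollary (Morse number).** *A closed connected Riemannian $n$-manifold with $\sec\cdot\operatorname{diam}^2\ge-a$ has a Morse function with at most $C(n,a)$ critical points. In particular, the Morse number of a closed connected $n$-manifold of non-negative sectional curvature is bounded in terms of $n$ alone.*

**Corollary (Number of cells).** *There is a number $C'(n,a)$ such that every $M$ as in the theorem is $G$-homotopy equivalent to a $G$-CW complex with at most $C'(n,a)$ cells. Hence $M/G$ is homotopy equivalent to a CW complex with at most $C'(n,a)$ cells.*

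The theorem applies, for example, to the unit sphere of any orthogonal representation of a compact Lie group, and the bound then depends only on the cohomogeneity.

The proof is by contradiction and gives no explicit value of $C(n,a)$. It also uses the smoothness of $M$, so it does not prove the last corollary for Alexandrov spaces that are not orbit spaces.

## 2. Regular functions on converging orbit spaces

The idea is to let a sequence of orbit spaces converge to an Alexandrov space $X$, possibly of lower dimension, and to cut $X$ by hypersurfaces that lift to the manifolds. Each part is either a product or a small box around a point. A lifted box is diffeomorphic to a lifted ball. That ball is either a single handle or, after rescaling, lies over a limit of larger dimension. The hypersurfaces are treated in the same way, one codimension higher.

Several ingredients are borrowed. Families of functions with mutually obtuse gradients, and the concave functions of Lemma 1, are due to Perelman [P] (see also [K], [Pe]). The use of smoothed distance functions comes from Grove-Shiohama [G-S]. The rescaling that raises the dimension is Yamaguchi's [Y]; we need a version for fibres of regular maps. Maxima of concave functions serve as Morse functions in the spirit of [G-R], and coverings by their superlevel sets appear in [Mi-Y]. For basic facts on Alexandrov spaces see [B-G-P] and [Pe].

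*Handles and smoothing.* Subsets of a $G$-manifold and functions on it are always invariant, and "compact" means compact modulo $G$. For a compact $G$-manifold $N$ with corners, $\mu(N)$ is computed after rounding the corners, and $\mu(\emptyset)=0$. We have:

**(H1)** $\mu(N\times[0,1])\le\mu(N)$.

**(H2)** If a hypersurface $N$, transverse to all faces, cuts $P$ into $A$ and $B$, then $\mu(P)\le\mu(A)+\mu(B)+\mu(N)$.

For (H1), multiply each handle of $N$ by an interval, replacing $W$ by $W\oplus\mathbf R$. For (H2), note that $P$ arises from $A\sqcup B$ by attaching $N\times[-1,1]$ along $N\times\{\pm1\}$, and replace $V$ by $V\oplus\mathbf R$.

For a locally semiconcave function $f$ on $M$, let $\partial f(y)\subset T_yM$ be its set of supergradients. This set is non-empty, compact, convex and normal to the orbit. It depends upper semicontinuously on $y$, and $d_yf(v)=\min_{\xi\in\partial f(y)}\langle\xi,v\rangle$. If $f$ is the distance to an orbit, $\partial f(y)$ is the convex hull of the vectors $-v$, where $v$ runs over the initial unit vectors of shortest geodesics from $y$ to that orbit.

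A *system* consists of continuous functions $f_1,\dots,f_l$ on an open set, together with conditions $f_a=0$ for $a\le k$ and $f_a\ge0$ or $f_a\le0$ for $a>k$, which define a compact set $P$. It is *transversal* if at each $y\in P$ the functions vanishing at $y$ are semiconcave near $y$, and every choice of one supergradient for each of them is linearly independent.

On a compact set, a semiconcave function $f$ is uniformly approximable by smooth functions whose gradients lie in any given neighbourhood of the graph of $\partial f$ ([G-W], [G-S]). To make an approximation $f_1$ invariant, replace it by $\int_G\chi(gy)f_1(gy)\,dg$, where $\chi\ge0$ is a cut-off function with $\int_G\chi(gy)\,dg=1$. The derivative of $\chi$ contributes only an error of the size of $|f_1-f|$.

So a sufficiently fine smoothing of a transversal system defines a $G$-manifold with corners. Strict inequalities between inner products of supergradients on compact sets pass to fine smoothings. Linear interpolation and Ehresmann's argument show that all fine smoothings give $G$-diffeomorphic manifolds. Thus $\mu(P)$ is well defined. The same argument gives:

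**(H3)** If the systems with functions $(1-\sigma)f_a+\sigma f'_a$, $0\le\sigma\le1$, are all transversal and define subsets of one compact set, then $\mu$ does not depend on $\sigma$.

We also need to remove a wall.

**(H4)** Let $P$ be defined by a smooth transversal system containing an inequality $\psi\le r$, and let $e$ be a smooth function. Assume that at each point of $P\cap\{e\ge0\}$, no convex combination of $\nabla e$ and $\nabla\psi$ lies in the span of the gradients of the other defining functions vanishing there. Then $\mu(P\cap\{e\le0\})=\mu(P)$.

Indeed, replace the inequalities $e\le0$ and $\psi\le r$ by $\widetilde{\max}(e-\sigma,\psi-r)\le0$, where $\widetilde{\max}\ge\max$ is a convex smoothing of the maximum in a thin neighbourhood of the diagonal. For $\sigma=0$ this rounds a corner of $P\cap\{e\le0\}$, and for large $\sigma$ it gives $P$. A point of the new wall either lies close to $P\cap\{e\ge0\}$, where the hypothesis persists, or has a neighbourhood on which the new function is $\psi-r$. So the system is transversal for all $\sigma\ge0$, and Ehresmann's argument applies.

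Transversality will come from the following fact.

**(L)** If vectors $\xi_1,\dots,\xi_p$ have pairwise negative inner products, then the coefficients of any non-trivial linear relation among them are all non-zero and of one sign. In particular, any $p-1$ of them are independent.

If both signs occurred, the positive and negative parts of the relation would be equal vectors with negative inner product. If all coefficients had one sign and that of $\xi_i$ vanished, pairing with $\xi_i$ would give a contradiction.

*Admissible functions.* Fix $n$. Let $M_j$ be Riemannian $G_j$-manifolds whose orbit spaces $X_j$ have dimension $\le n$ and a common lower curvature bound. Assume the $X_j$ converge, in the pointed Gromov-Hausdorff sense, to a space $X$ of dimension $m\ge1$. We realize the convergence inside one proper metric space.

For $y_j\in M_j$ we write $y_j\to x$ if the orbits of $y_j$ tend to $x$. A statement about $M_j$ holds *near $x$* if it holds over a fixed neighbourhood of $x$ for all large $j$. Distances in $X$ and $X_j$ are written $|xy|$, the distance function from $p$ is $d_p$, the space of directions at $x$ is $\Sigma_x$, and $\tilde\angle$ denotes a comparison angle. A function is *$\lambda$-concave* if its second derivative along unit speed geodesics is at most $\lambda$. Neighbourhoods are always taken so small that geodesics joining their points stay where the stated estimates hold.

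An *admissible function* on an open set $U\subset X$ is a sequence of functions $f^j$, called its *lifts*, with the following properties near each point of $U$:

- as functions on $X_j$, they are $L$-Lipschitz and $\lambda$-concave, with $L$ and $\lambda$ independent of $j$;
- as functions on $M_j$, they are locally semiconcave;
- they converge uniformly to a function on $X$, also denoted by $f$.

For example, $d_p$ is admissible on $X-\{p\}$, with lifts $d_{p_j}$ for any $p_j\to p$. Admissibility is preserved by taking minima and by composing with $C^2$ functions whose partial derivatives are non-negative. The supergradients of the result are the corresponding non-negative combinations of supergradients.

For admissible $f$ and $g$, let $\langle f,g\rangle_x$ be the supremum of all subsequential limits of $\langle\xi_j,\zeta_j\rangle$, where $y_j\to x$, $\xi_j\in\partial f^j(y_j)$ and $\zeta_j\in\partial g^j(y_j)$. It is upper semicontinuous in $x$, subadditive in each argument, and bounded by the product of the Lipschitz constants. For $p,q\ne x$, angle comparison gives
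$$\langle d_p,d_q\rangle_x\le\cos\tilde\angle pxq.\tag{1}$$
We also have
$$\langle f,d_p\rangle_x\le-\min\{d_xf(v): v\text{ is the direction of a geodesic from }x\text{ to }p\}.\tag{2}$$
To see this, let $\gamma_j$ be shortest geodesics from $y_j$ to the orbit $p_j$, converging to a geodesic from $x$ to $p$. For small fixed $t$,
$$\langle\xi_j,\gamma_j'(0)\rangle\ge\frac{f^j(\gamma_j(t))-f^j(y_j)}t-\frac{\lambda t}2 .$$
Let $j\to\infty$ and then $t\to0$.

Consequently, if the *limit* function $f$ is $\lambda$-concave along the geodesics from $x$ to $p$, then
$$\langle f,d_p\rangle_x\le\frac{f(x)-f(p)}{|xp|}+\frac\lambda2|xp|.\tag{3}$$
Here $\lambda$ may be very negative even though the lifts are not concave.

*Regular families and pieces.* We call $f$ and $g$ *obtuse* at $x$ if $\langle f,g\rangle_x<0$. A *witness* for a finite family at $x$ is an admissible function that is obtuse at $x$ to every member. A family is *regular* at $x$ if it is pairwise obtuse and has a witness there. These conditions are open in $x$.

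By (L), the supergradients of the lifts of a regular family are independent near $x$. At a principal orbit they lie in a space of dimension $\dim X_j$. So a regular family has at most $n$ members.

A *piece of codimension $k$* is given by a compact set $\Omega$ in the ambient metric space and functions $f_1,\dots,f_l$ on $\Omega\cap X$, each a uniform limit of continuous functions on $\Omega\cap X_j$. We impose the conditions $f_a=0$ for $a\le k$, and $f_a\ge0$ or $f_a\le0$ for $a>k$. We require that the set $P$ so defined lie in the interior of $\Omega$, and that at each $x\in P$ the functions vanishing at $x$ be admissible near $x$ and regular at $x$. These functions are the *walls* at $x$.

For large $j$ the lifted conditions form a transversal system in $M_j$. It defines the *lift* $P_j$ of $P$.

*Three local constructions.*

**Lemma 1 (Concave functions).** *For $x_0\in X$ there are points $q_1,\dots,q_s\ne x_0$ and numbers $\theta\in(0,\pi/2)$, $\lambda_0\ge0$ with the following properties.*

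*(a) $\tilde\angle q_\alpha x_0q_{\alpha'}>\theta$ for $\alpha\ne\alpha'$.*

*(b) If $\xi_1,\dots,\xi_s$ are directions with mutual angles $\ge\theta$ at a point of an Alexandrov space of dimension $\le m$, then $\sum_\alpha\cos^2\angle(\xi_\alpha,v)\ge\sin^2\theta$ for every direction $v$ at that point.*

*(c) For all $\beta\in(0,1]$ and $\Gamma>0$ there is a $\beta$-Lipschitz admissible function $u$ near $x_0$, with $u(x_0)=0$, such that*
$$u''\le\lambda_0-\Gamma\sum_\alpha(d_{q_\alpha}')^2$$
*in the sense of distributions along unit speed geodesics of $X$ and of $X_j$ near $x_0$. The limit $u$ is $(\lambda_0-\Gamma\sin^2\theta)$-concave near $x_0$.*

*Proof.* This is the construction of [P, 3.6]. Since $\Sigma_{x_0}$ has dimension $m-1$, it contains $s\ge c\,\theta^{1-m}$ geodesic directions with mutual angles $\ge2\theta$, where $c>0$ does not depend on $\theta$. Take $q_\alpha$ in these directions, close enough to $x_0$ for (a).

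In a space of directions of dimension $\le m-1$, the band $\{|\angle(\cdot,v)-\pi/2|<\theta\}$ contains at most $c'(m)\theta^{2-m}$ points with mutual distances $\ge\theta$, and none if $m=1$. This follows from the non-contracting map to the round sphere that preserves the distance from $v$ [B-G-P, §10]. So (b) holds for small $\theta$.

Let the $d_{q_\alpha}$ be $\lambda_0$-concave near $x_0$, and put
$$u=\frac\beta s\sum_\alpha\chi\big(d_{q_\alpha}-|q_\alpha x_0|\big),\qquad\chi(t)=\frac t2-\frac{s\Gamma}{2\beta}t^2 .$$
Near $x_0$ we have $0\le\chi'\le1$, which gives the inequality in (c).

Finally, suppose a 1-Lipschitz function $b$ decreases at unit speed along a geodesic leaving $z$ in the direction $\xi$, and is differentiable at $z$ along a geodesic $\gamma$ through $z$. The first variation formula, applied to both halves of $\gamma$, gives
$$(b\circ\gamma)'=-\cos\angle(\xi,\gamma')\quad\text{at }z.\tag{4}$$
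Now (a), (b) and (4) give the last assertion of (c). ∎

Let $\{f_a\}$ be regular at $x_0$. A pair $(w,K)$, with $K>0$, is *adapted* to this family if $w$ is a 1-Lipschitz witness and there are $\varepsilon,\lambda>0$ with $2K\varepsilon>\lambda$ such that, near $x_0$:

- each $f_a^j$ is $\lambda$-concave;
- the supergradients of $f_a^j$ have inner products $\le-\varepsilon$ with those of $w^j$.

Adapted pairs exist, and remain adapted to subfamilies at nearby points. For the empty family we may take $w=0$.

By (3), each $e=f_a$ satisfies
$$\big\langle e,\ d_y+K|xy|\,w\big\rangle_x<\frac{e(x)-e(y)}{|xy|}\qquad\text{for all }x\ne y\text{ near }x_0.\tag{$*$}$$
Since the lifts $f_a^j$ are themselves $\lambda$-concave, the same inequality holds in $M_j$ for all their supergradients, at all pairs of distinct orbits near $x_0$. We refer to this as $(*)_j$.

Also by (3), an $L$-Lipschitz admissible function whose limit is $(-\Lambda)$-concave, with $\Lambda>2KL$, satisfies $(*)$ for every 1-Lipschitz $w$, and with $K$ replaced by any smaller positive number. We call such a function *$K$-strong*.

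**Lemma 2 (Peaks and bumps).** *Let $\{f_a\}$ be regular at $x_0$ with all $f_a(x_0)=0$, and let $(w,K)$ be adapted to it.*

*(a) There is an $L$-Lipschitz admissible function $g$ near $x_0$, obtuse to every $f_a$, such that $g(x_0)=0$ and $g<0$ at all other points near $x_0$ where all $f_a\ge0$. Along geodesics of $X$ and $X_j$ near $x_0$,*
$$g''\le\lambda_1-\Gamma\sum_\alpha(d'_{q_\alpha})^2,\qquad\text{where }\lambda_1\ge0\text{ and }\Gamma\sin^2\theta>2KL+\lambda_1 .$$
*In particular $g$ is $K$-strong.*

*(b) For every small closed ball $D$ about $x_0$ there is a $K$-strong admissible function $h$ near $D$ such that $h(x_0)>0$, $h<0$ on the boundary sphere, and $h$ is obtuse to $f_a$ at each point of $D$ where $f_a=0$.*

*Proof.* Assume $w(x_0)=0$. Let $v\in\Sigma_{x_0}$ satisfy $df_a(v)\ge0$ for all $a$. Choose a point $p$ joined to $x_0$ by a unique geodesic, whose direction $v'$ is so close to $v$ that $df_a(v')>-\varepsilon/2$ for all $a$ and $\cos\angle(v,v')>1/2$. By (2), the function
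$$e_p=d_p-|px_0|+w/2$$
is obtuse to every $f_a$ at $x_0$. Moreover $de_p(v)<0$.

By compactness of $\Sigma_{x_0}$, finitely many points $p$ suffice for all such $v$. Let $g_0$ be the minimum of $w$ and these $e_p$. It is obtuse to every $f_a$ at $x_0$, and the differential of $\min_a(g_0,f_a)$ at $x_0$ is negative on $\Sigma_{x_0}$. By semiconcavity there is $c>0$ with
$$\min_a\big(g_0(x),f_a(x)\big)\le-c|xx_0|\quad\text{near }x_0.\tag{5}$$

Take $u$ from Lemma 1 and put
$$g=g_0+u,\qquad h=\min_a(g_0,f_a+\tau)+u+\tau .$$
Choose $\beta\le c/2$ so small that adding $u$ destroys none of the obtuseness relations between $g_0$ and $f_a$, or between $f_{a'}$ and $f_a$, near $x_0$. The Lipschitz constant $L$, and the concavity constant $\lambda_1$ that disregards the term with $\Gamma$, can be chosen for both $g$ and $h$ independently of $\Gamma$ and $\tau$. Then choose $\Gamma$ with $\Gamma\sin^2\theta>2KL+\lambda_1$. Now (a) follows from (5).

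For (b), let $D$ have small radius $r$ and take $\tau=cr/5$. Then $h(x_0)=\tau$, and on the sphere $h\le-cr+2\tau+cr/2<0$. By (5), the minimum in the definition of $h$ is less than $\tau$ throughout $D$. Hence the term $f_a+\tau$ does not attain that minimum near any point where $f_a=0$. The remaining terms give the obtuseness. ∎

**Lemma 3 (Radial function).** *Let $\mathcal E$ be a finite family of admissible functions satisfying $(*)$ near $x_0$ for one pair $(w,K)$, with $w(x_0)=0$. Put $\psi=d_{x_0}\exp(Kw)$. Then at every $x\ne x_0$ close enough to $x_0$:*

*(i) $\psi$ is obtuse to each $e\in\mathcal E$ with $e(x)\le e(x_0)$;*

*(ii) the family consisting of $\psi$ and all $e\in\mathcal E$ with $e(x)\ge e(x_0)$ has a witness.*

*Proof.* Up to a positive factor, $\psi$ has the same products at $x$ as $d_{x_0}+K|xx_0|w$. So (i) follows from $(*)$.

Suppose (ii) fails at points $x_l\to x_0$. We may assume that the subfamily $\mathcal E'$ in (ii) is the same for all $l$, and that the directions from $x_0$ to $x_l$ converge to $v$. By semiconcavity, $de(v)\ge0$ for $e\in\mathcal E'$.

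Apply $(*)$ with $x=x_0$ and $y$ one of the $x_l$. It provides a witness for $\mathcal E'$ at $x_0$. After scaling, we get a 1-Lipschitz $w'$ and $\varepsilon'>0$ with $\langle e,w'\rangle_{x_0}\le-\varepsilon'$ for $e\in\mathcal E'$.

Choose $p$ joined to $x_0$ by a unique geodesic whose direction $v'$ satisfies $de(v')>-\varepsilon'/4$ for $e\in\mathcal E'$ and $\cos\angle(v,v')>1/2$. By (2), $d_p+w'/4$ is a witness for $\mathcal E'$ at $x_0$, hence at $x_l$ for large $l$. Comparison gives $\liminf\tilde\angle x_0x_lp\ge\pi-\angle(v,v')$. So by (1),
$$\big\langle d_p+w'/4,\ d_{x_0}+K|x_lx_0|w\big\rangle_{x_l}\le-\tfrac12+\tfrac14+o(1)<0 .$$
Thus $d_p+w'/4$ is also obtuse to $\psi$ at $x_l$, a contradiction. ∎

We shall prove the theorem of §1 in the following stronger form.

**Theorem (Lifts of a piece).** *For every convergent sequence as above and every piece $P\subset X$, the numbers $\mu(P_j)$ are bounded for large $j$.*

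## 3. Proof of theorem

*Reduction to pieces.* Suppose the theorem of §1 fails, and take $M_j$ satisfying its hypotheses with $\mu(M_j)\to\infty$. A single orbit is one handle, so we may assume $X_j$ is not a point and rescale it to diameter 1. Then $X_j$ has curvature $\ge-a$. By Gromov's compactness theorem, a subsequence converges to a compact space $X$ of dimension $m\ge1$. The space $X$ is a piece of codimension 0 with no walls, and its lifts are the $M_j$. This contradicts the theorem on lifts of a piece, which we now prove.

We use downward induction on $m\le n$, for all convergent sequences at once. For fixed $m$ we use downward induction on the codimension $k$. A piece of codimension $k>n$ is empty, and so are its lifts for large $j$.

So let $P$ have codimension $k$. Assume the result for limits of dimension greater than $m$, and for pieces of codimension $k+1$ in limits of dimension $m$. It suffices to find, in any subsequence, a further subsequence on which $\mu$ is bounded. We therefore pass to subsequences freely.

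*Case of a small ball.* Let $x_0\in P$, let $f_a$ be the walls at $x_0$, and let $(w,K)$ be adapted to them with $w(x_0)=0$. We prove the following.

**Claim.** *The function $\psi=d_{x_0}\exp(Kw)$ has lifts such that, for every small $r>0$, the set $B=P\cap\{\psi\le r\}$ is a piece and $\mu(B_j)$ is bounded.*

That $B$ is a piece follows from Lemma 3. Take $g$ from Lemma 2(a). Fix a small closed ball $D$ about $x_0$ on which all the local estimates hold and $|Kw|<1/4$. Let $D_j\subset M_j$ be the compact set lying over the corresponding ball of the ambient space.

The function $\min_af_a^j$ increases at rate at least $\varepsilon$ along $-\xi$ for $\xi\in\partial w^j$. So its sum with $-\varepsilon/2$ times a distance function has no local maximum near $x_0$. Maximizing such a sum over small balls shows that $D_j\cap\{f_a^j\ge0\text{ for all }a\}$ contains points tending to $x_0$. Let $y_j$ maximize $g^j$ on this set. By Lemma 2(a), $y_j\to x_0$.

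We have $f_a^j(y_j)=0$ for all $a$. For if $f_a^j(y_j)>0$ and $\xi\in\partial f_a^j(y_j)$, then moving along $-\xi$ increases $g^j$ and all the other $f_{a'}^j$.

Normalize $w^j(y_j)=0$ and lift $\psi$ by
$$\psi^j=d_{y_j}\exp(Kw^j).$$
On $D_j$ we have $d_{y_j}/2\le\psi^j\le2d_{y_j}$. By $(*)_j$, at any point of $D_j$ off the orbit of $y_j$,
$$f_a^j\le0\ \Longrightarrow\ \langle\xi,\zeta\rangle<0\quad\text{for all }\xi\in\partial f_a^j,\ \zeta\in\partial\psi^j.\tag{6}$$

Call a point of $D_j$ off that orbit *bad* if all $f_a^j\ge0$ there and some supergradients of $g^j$ and $\psi^j$ there have non-negative inner product. Let $\rho_j$ be the largest distance from a bad point to the orbit of $y_j$, and put $\rho_j=0$ if there is no bad point. The largest distance is attained, by upper semicontinuity of supergradients. Since $g$ is $K$-strong, Lemma 3(i) and Lemma 2(a) give $\rho_j\to0$.

At a point of $D_j$ that is off the orbit of $y_j$ and not bad, consider $\psi^j$ and the vanishing $f_a^j$. If some $f_a^j$ is negative there, add it to this family; otherwise add $g^j$. By (6), the supergradients of the enlarged family have pairwise negative inner products. By (L), those of the original family are independent. So (H3) gives, for small $r$ and large $j$,
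$$\mu(B_j)=\mu\big(P_j\cap\{\psi^j\le t\}\big)\qquad\text{for }2\rho_j<t\le r.\tag{7}$$
Passing to a subsequence, either all $\rho_j=0$ or all $\rho_j>0$.

*Case where $\rho_j=0$.* We show $\mu(B_j)\le1$. Fix $j$, write $y=y_j$, and let $H$ be its isotropy group. Each compact convex set $\partial f_a^j(y)$ contains an $H$-fixed vector $\xi_a$. On a tube around the orbit of $y$ define invariant smooth functions by $\ell_a(\exp v)=\langle\xi_a,v\rangle$, for $v$ normal to the orbit at $y$.

Interpolate linearly from $(f_a^j,\psi^j)$ to $(\ell_a,d_y)$, and let $f_a^\sigma,\psi^\sigma$ be the intermediate functions. As $v\to0$, the supergradients of $f_a^\sigma$ at $\exp v$ approach $\partial f_a^j(y)$, so they are uniformly independent. Those of $\psi^\sigma$ approach the radial unit vector $\partial_r$. For $\xi\in\partial f_a^\sigma(\exp v)$ we have, uniformly in $\sigma$,
$$\langle\xi,\partial_r\rangle=f_a^\sigma(\exp v)/|v|+o(1).$$
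Indeed, by semiconcavity the left side lies, up to $O(|v|)$, between the difference quotients of $f_a^\sigma$ on the radial segments $[0,|v|]$ and $[|v|,2|v|]$. Both quotients equal $d_yf_a^\sigma(v/|v|)+o(1)$.

Thus the supergradients of the vanishing $f_a^\sigma$ are almost orthogonal to those of $\psi^\sigma$. For small $t$, all the interpolated systems with the inequality $\psi^\sigma\le t$ are therefore transversal. The last of them defines $G_j\times_HZ$, where $Z$ is cut out of a Euclidean ball by independent $H$-invariant linear equations and inequalities. After rounding, $Z$ is the disc of a representation of $H$. This is one handle, and (7) and (H3) finish this case.

*Case where $\rho_j>0$.* Multiply the metric of $M_j$ by the length factor $1/\rho_j$. A subsequence of the rescaled orbit spaces, based at $y_j$, converges to a non-negatively curved space $(Y,y)$ of dimension $\le n$.

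We first show $\dim Y>m$. Let $x_j$ be a bad point at distance $\rho_j$. There are $\xi\in\partial g^j(x_j)$ and $\zeta\in\partial d_{y_j}(x_j)$ with $\langle\xi,\zeta\rangle\ge-KL\rho_j$. So some shortest geodesic $\gamma_j$ from $x_j$ to the orbit of $y_j$ satisfies
$$(g^j\circ\gamma_j)'(0+)\le\langle\xi,\gamma_j'(0)\rangle\le KL\rho_j .$$
Also $g^j(x_j)\le g^j(y_j)$. Integrating the inequality of Lemma 2(a) twice along $\gamma_j$ gives
$$\Gamma\int_0^{\rho_j}(\rho_j-t)\sum_\alpha\big((d_{q_\alpha}\circ\gamma_j)'\big)^2dt\le\Big(KL+\frac{\lambda_1}2\Big)\rho_j^2 .$$

After passing to a subsequence, the rescaled $\gamma_j$ converge to a unit speed geodesic $\gamma:[0,1]\to Y$. The functions $(d_{q_\alpha}-d_{q_\alpha}(y_j))/\rho_j$ converge to 1-Lipschitz functions $b_\alpha$ on $Y$. Weak lower semicontinuity of the integral yields
$$\int_0^1(1-t)\sum_\alpha\big((b_\alpha\circ\gamma)'\big)^2dt\le\frac{2KL+\lambda_1}{2\Gamma}<\frac{\sin^2\theta}2 .$$
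So at some interior point $z$ of $\gamma$ all the derivatives exist and the sum of their squares is less than $\sin^2\theta$.

Take points of $\gamma_j$ tending to $z$, and geodesics from them to the lifts of $q_\alpha$. These geodesics subconverge to rays from $z$ along which $b_\alpha$ decreases at unit speed. By Lemma 1(a) and angle comparison, the directions $\xi_\alpha$ of these rays have mutual angles $\ge\theta$. By (4),
$$\sum_\alpha\cos^2\angle(\xi_\alpha,\gamma')<\sin^2\theta .$$
Lemma 1(b) now gives $\dim Y>m$.

Next we identify $B_j$ with the lift of a piece in $Y$. After passing to a subsequence, $f_a^j/\rho_j$ and $w^j/\rho_j$ define admissible functions $\hat f_a$ and $\hat w$ on all of $Y$. Their limits are concave and vanish at $y$. Inner products of supergradients are unchanged by the rescaling. So the $\hat f_a$ are pairwise obtuse everywhere, and $\langle\hat f_a,\hat w\rangle\le-\varepsilon$.

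There is $R>2$ with the following property. For each $x\in Y$ with $|xy|\ge R/2$ there is $p\ne x$ such that
$$\cos\tilde\angle yxp<-\tfrac34,\qquad\text{and}\qquad\hat f_a(p)\ge0\ \text{ whenever }\hat f_a(x)=0.\tag{8}$$
Otherwise, take points $x_l\to\infty$ at which this fails and at which the same $\hat f_a$ vanish. Geodesics from $y$ to $x_l$ subconverge to a ray $c$, and by concavity those $\hat f_a$ are non-negative on $c$. By Toponogov's theorem, $x_l$ lies within $o(|x_ly|)$ of $c(|x_ly|)$. Then $p=c(2|x_ly|)$ satisfies (8) for large $l$, a contradiction.

Let $x$ and $p$ be as in (8). By (3), each $\hat f_a$ vanishing at $x$ has non-positive product at $x$ with both $d_y$ and $d_p$. Hence it is obtuse to $d_y+\hat w/4$ and to $d_p+\hat w/4$. By (1), for $0\le\sigma\le1$,
$$\big\langle d_y+\sigma\hat w/4,\ d_p+\hat w/4\big\rangle_x\le-\tfrac34+\tfrac14+\tfrac5{16}<0.\tag{9}$$
So the conditions on the $\hat f_a$ inherited from $P$, together with $d_y+\hat w/4\le R$, define a piece $\hat P\subset Y$. Since $\dim Y>m$, the numbers $\mu(\hat P_j)$ are bounded by induction.

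Finally, work in the rescaled metric and interpolate linearly from $\psi^j/\rho_j$ to the lift of $d_y+\hat w/4$. The level $R$ of every intermediate function lies over the annulus $R/2\le d_{y_j}\le2R$. There its supergradients are within $o(1)$ of those of the lift of $d_y+\sigma\hat w/4$. They have negative inner products with the supergradients of the vanishing $f_a^j$, because this holds at both ends of the interpolation, at the first end by (6).

By (9) and compactness of the annulus, for large $j$ there is at each point of such a level a vector having negative inner products with all these supergradients. By (L), the intermediate systems are transversal. So (H3), and (7) with $t=R\rho_j$, give $\mu(B_j)=\mu(\hat P_j)$. This proves the claim.

*General case.* At each point of $P$ choose a pair adapted to the walls there, and a function $h$ as in Lemma 2(b). Take its ball so small that the pair is adapted throughout it and no other defining function of $P$ vanishes on it. Finitely many of these functions $h_i$, with balls $D_i$ and pairs $(w_i,K_i)$, satisfy $P\subset\bigcup_i\{h_i>0\}$. Extend the positive parts $(h_i)_+$ by zero outside $D_i$, and put
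$$\varphi=\max_i(h_i)_+ .$$

For $x\in P$, let $J(x)$ be the family of walls at $x$, and $I(x)$ the family of those $h_i$ with $h_i(x)=\varphi(x)$. Each member of $I(x)$ is obtuse at $x$ to each member of $J(x)$. Call $x$ *critical* if $J(x)\cup I(x)$ has no witness at $x$.

There are only finitely many critical points. To see this, fix $x_0\in P$. Near $x_0$ we have $J(x)\subset J(x_0)$ and $I(x)\subset I(x_0)$. Let $(w,K)$ be the pair with least $K_i$ among those of $I(x_0)$, with $w$ shifted so that $w(x_0)=0$. It is adapted to $J(x_0)$, and all members of $J(x_0)\cup I(x_0)$ satisfy $(*)$ for it.

Suppose $x\ne y$ are points of $P$ near $x_0$ with the same $J$ and $I$, and $\varphi(x)\le\varphi(y)$. By $(*)$, the function $d_y+K|xy|w$ is a witness at $x$. So each pair $(J,I)$ accounts for at most one critical point near $x_0$, and compactness of $P$ gives finiteness.

For each critical point $x_0$, form $\psi$ from this pair $(w,K)$, with the lifts given by the claim. Choose $r$ so small that:

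- the claim holds for $B=P\cap\{\psi\le r\}$;
- Lemma 3 holds on $B$ for $J(x_0)\cup I(x_0)$, and $J(x)\subset J(x_0)$, $I(x)\subset I(x_0)$ for $x\in B$;
- the balls $\{\psi\le r\}$ of distinct critical points are disjoint.

We cut $\psi$ off at a level slightly above $r$ and extend it by that constant.

Write $t=\varphi(x_0)$. By Lemma 3, at the points of $B$ with $\psi=r$ and $\varphi=t$, the function $\psi$ is obtuse to $J(x)\cup I(x)$, and $J(x)\cup I(x)\cup\{\psi\}$ has a witness. These conditions are open. So for small $\delta>0$ they hold wherever $\psi=r$ and $|\varphi-t|\le2\delta$. We also require the intervals $[t-2\delta,t+2\delta]$ of distinct critical values to be disjoint.

The function $\varphi$ need not be admissible, so we replace it by
$$\varphi_\nu=\Big(\sum_i(h_i)_+^\nu\Big)^{1/\nu},\qquad\nu\ge3 .$$
This function is admissible near $P$ and tends uniformly to $\varphi$ as $\nu\to\infty$. The supergradients of its lifts are combinations of those of the $h_i^j$, with coefficients $\big((h_i^j)_+/\varphi_\nu^j\big)^{\nu-1}$. Hence $\varphi_\nu$ is obtuse to $J(x)$ at each $x\in P$.

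The largest coefficient is bounded below independently of $\nu$. The coefficients of the $h_i\notin I(x)$ tend to 0 uniformly near $x$. So a function obtuse to $I(x)$ at $x$ is obtuse to $\varphi_\nu$ on a fixed neighbourhood of $x$ for all large $\nu$.

By compactness we can fix $\nu$ with $|\varphi_\nu-\varphi|<\delta/2$ on $P$ and with the following properties. Here $B,\psi,r,t$ range over the data of the critical points.

**(P1)** $J(x)\cup\{\varphi_\nu\}$ is regular at each $x\in P$ outside the sets $\{\psi<r,\ |\varphi-t|<\delta/2\}$.

**(P2)** $J(x)\cup\{\varphi_\nu,\psi\}$ is regular at each $x\in B$ with $\psi=r$ and $|\varphi_\nu-t|\le\delta$.

**(P3)** $J(x)\cup\{\varphi_\nu,\psi\}$ is pairwise obtuse at each $x\in B$ with $\varphi_\nu\le t-\delta$.

**(P4)** At each $x\in B$ with $\varphi_\nu\ge t+\delta$, both $\varphi_\nu$ and $\psi$ are obtuse to $J(x)$, and $J(x)\cup\{\varphi_\nu,\psi\}$ has a witness.

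Property (P3) comes from Lemma 3(i) on the compact set $B\cap\{\varphi\le t-\delta\}$. Property (P4) comes from Lemma 3(i) and (ii) on $B\cap\{\varphi\ge t+\delta/2\}$.

Cut $P$ along the levels $\varphi_\nu=t\pm\delta$, for all critical values $t$. Then cut each slab $\{|\varphi_\nu-t|\le\delta\}$ along the spheres $\psi=r$ of the critical points with value $t$. By (P1) and (P2), all the cutting hypersurfaces are pieces of codimension $k+1$. So their lifts have bounded $\mu$, by induction. The parts that result are of two kinds.

On a part of the first kind, $\varphi_\nu$ together with the other walls is regular everywhere, again by (P1) and (P2). Its lift, after fine smoothing, is the product of an interval with a level set of $\varphi_\nu^j$. That level set is the lift of a piece of codimension $k+1$. By (H1) and induction, the lift of the part has bounded $\mu$.

A part of the second kind is a box
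$$Q=B\cap\{|\varphi_\nu-t|\le\delta\}.$$
We show $\mu(Q_j)=\mu(B_j)$ for large $j$. Pass to fine smoothings of the lifts, and let $E$ be the span of the gradients of the walls of $P_j$ at the point considered.

- Where $\varphi_\nu\le t-\delta$, no convex combination of $-\nabla\varphi_\nu$ and $\nabla\psi$ lies in $E$. This follows from (P3) and (L), since in such a relation $\nabla\varphi_\nu$ and $\nabla\psi$ could not have non-zero coefficients of the same sign.
- Where $\varphi_\nu\ge t+\delta$, no convex combination of $\nabla\varphi_\nu$ and $\nabla\psi$ lies in $E$. Indeed, by (P4) such a combination, the gradients of the walls and the gradient of a witness have pairwise negative inner products, and (L) applies.

So (H4) removes the two walls $\varphi_\nu=t\pm\delta$ in turn, and $\mu(Q_j)=\mu(B_j)$. This number is bounded by the claim.

The number of cuts does not depend on $j$. By (H2), $\mu(P_j)$ is bounded. This completes both inductions, and proves the theorem on lifts of a piece and the theorem of §1. ∎

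*Proof of the corollaries.* The first is the case of trivial $G$.

For the second we use induction on $n$. If $n=0$, then $M$ is one orbit. In general, up to $G$-homotopy equivalence, attaching a handle amounts to attaching $G\times_HD(V)$ along $G\times_HS(V)$.

Since $(V\oplus W)/H$ has dimension $\le n$, the space $S(V)/H$ has dimension $\le n-1$. It is empty, or consists of two points, or is connected and non-negatively curved. By induction, $S(V)$ is $H$-homotopy equivalent to an $H$-CW complex with at most $c=\max(2,C'(n-1,0))$ cells. The cone on this complex is obtained from its base by attaching at most $1+c$ cells. By equivariant cellular approximation we may therefore take $C'(n,a)=(1+c)\,C(n,a)$. Passing to orbit spaces gives the assertion on $M/G$. ∎
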